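\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divisor}{div}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\newcommand{\Fbar}{\overline{\F}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[]{A Short Proof that Elliptic Curves over\\ Totally Real Fields are Modular}
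\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, computer-free proof of the theorem of Derickx, Najman and
Siksek on the modularity of elliptic curves over totally real cubic fields.
The proof makes no use of the degree, and so applies to every totally real
field. It adapts and simplifies a prime switch introduced by OpenAI for
imaginary quadratic fields.
\end{abstract}
\maketitle

\section{Introduction}

An elliptic curve $E$ of conductor $\cN$ over a totally real number field $K$
is called \textbf{modular} if $L(E,s)=L(\ff,s)$ for some Hilbert newform $\ff$
over $K$ with level $\cN$, parallel weight $2$ and rational Hecke eigenvalues.
The \textbf{modularity conjecture} predicts that this always happens. For
$K=\Q$ it was settled by Wiles, Taylor, Breuil, Conrad and Diamond
\cite{Wiles,TW,BCDT}. For general $K$, the Langlands--Tunnell theorem and
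Wiles' $3$--$5$ switch, combined with later modularity lifting theorems, give
the following criterion \cite[Theorem 3]{FHS}.

\begin{thm}[Freitas, Le Hung and Siksek]\label{thm:5}
An elliptic curve $A$ over a totally real field $L$ is modular whenever
$G_{L(\zeta_5)}$ acts absolutely irreducibly on $A[5]$.
\end{thm}

The difficulty lies with the curves that escape this criterion and its
analogues at $3$ and $7$. The established approach is to regard them as points
on modular curves, and to determine those points one degree at a time. This was
done for real quadratic fields in \cite{FHS}, then for cubic fields in
\cite{DNS}, and later by Box \cite{Box} for quartic fields not containing
$\sqrt5$.

\begin{thm}[Derickx, Najman and Siksek]\label{thm:cubic}
The modularity conjecture holds over every totally real cubic field.
\end{thm}

The proof in \cite{DNS} relies on the residually dihedral lifting theorems of
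Thorne \cite{Thorne} and Kalyanswamy \cite{Kalyanswamy}. It then studies the
cubic points on modular curves of genus $3$ and $6$, using the
Kolyvagin--Logach\"ev theorem and machine computations of Riemann--Roch spaces,
a Mordell--Weil sieve and a formal immersion.

A recent preprint of OpenAI \cite{OAI} treats imaginary quadratic fields in a
different way. For a large prime $p$ it constructs a cyclic cover of degree $3p$
of (a twist of) the given elliptic curve, branched at two points. The pieces of
its cohomology belonging to characters of orders $3$, $3p$, $p$, $1$ form a
chain of congruences, which joins the given curve to an elliptic curve with
large mod $5$ image. In this note we carry that construction over to totally
real fields, and obtain Theorem~\ref{thm:cubic} as a special case of the
following.

\begin{thm}\label{thm:main}
Every elliptic curve over a totally real number field is modular.
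\end{thm}

The covers of Section~\ref{sec:covers} with their homology basis, the chain
\eqref{eqn:chain}, and the plan of obtaining irreducibility from monodromy and
Hilbert's theorem are all due to \cite{OAI}. Behind them lie the curves with
real multiplication of Tautz, Top and Verberkmoes \cite{TTV}, Mestre
\cite{Mestre} and Ellenberg \cite{Ellenberg}, and Darmon's congruences between
rigid local systems \cite{Darmon}. What we add is as follows.
\begin{itemize}
\item We descend the cover, together with each of its deck transformations, to a
totally real field. The lifting theorem there asks nothing about reduction
types, so the local and genericity conditions arranged in \cite{OAI} are not
needed.
\item A single point count gives the independence of $\ell$ and all the
congruences.
\item A shear of the torus gives the monodromy. This replaces the two semistable
degenerations and the vanishing cycle calculation of \cite{OAI}.
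\end{itemize}

\bigskip

No result proved in \cite{DNS}, \cite{Thorne}, \cite{Kalyanswamy} or \cite{OAI}
is assumed, and nothing is computed by machine. Apart from classical facts about
Hilbert modular forms, the automorphic inputs are Theorem~\ref{thm:5} and the
lifting theorem from which it is deduced. The proof in \cite{DNS} depends on
both of these as well.

\section{Residual images and modularity}

Number fields are subfields of $\Qbar\subset\C$, and $G_L=\Gal(\Qbar/L)$. For
each prime $\ell$ we fix an embedding $\Qbar\to\Qbar_\ell$. Frobenius elements
are arithmetic, and the cyclotomic character $\epsilon_\ell$ has Hodge--Tate
weight $1$. By a \textbf{newform} we mean a cuspidal Hilbert newform of parallel
weight $2$. Its $\ell$-adic representation satisfies
$\tr\rho_{\ff,\ell}(\Frob_\fq)=a_\fq(\ff)$ for almost all primes $\fq$. All
$\ell$-adic representations have coefficients in $\Qbar_\ell$, and $\rhobar$ is
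the semisimplified reduction of $\rho$, with coefficients in $\Fbar_\ell$.

We use the lifting theorem of Kisin \cite{Kisin}, Gee \cite{Gee} and
Barnet-Lamb, Gee and Geraghty \cite{BGG}, as formulated by Breuil and Diamond.

\begin{thm}\label{thm:lift}
Let $L$ be a totally real field and $\ell\ne 2,5$ a prime. Let
$\rho:G_L\to\GL_2(\Qbar_\ell)$ be continuous and unramified almost everywhere,
with determinant $\epsilon_\ell$. Assume that
\begin{itemize}
\item $\rho$ is de Rham above $\ell$, with Hodge--Tate weights $\{0,1\}$ for
every embedding $L\to\Qbar_\ell$;
\item the restriction of $\rhobar$ to $G_{L(\zeta_\ell)}$ is irreducible;
\item $\rhobar\cong\rhobar_{\ff,\ell}$ for some newform $\ff$ over $L$.
\end{itemize}
Then $\rho\cong\rho_{\fg,\ell}$ for some newform $\fg$ over $L$.
\end{thm}

This is \cite[Th\'eor\`eme 3.2.2]{BD}, with the determinant and the local data
taken to be those of $\rho$ itself, as in \cite[Section 2]{FHS}. See also
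\cite[Section 9]{KT}.

We also use Serre's open image theorem \cite{Serre}: if $E/K$ has no complex
multiplication over $\Qbar$, then $\rho_{E,\ell}(G_K)$ is open in
$\GL_2(\Z_\ell)$ for every $\ell$, and is the whole group for almost all $\ell$.
The next lemma is standard.

\begin{lem}\label{lem:descent}
Let $L/K$ be an abelian extension of totally real number fields, and let $E/K$
be an elliptic curve without complex multiplication. If
$\rho_{E,\ell}|_{G_L}\cong\rho_{\fg,\ell}$ for some prime $\ell$ and some
newform $\fg$ over $L$, then $E$ is modular.
\end{lem}
\begin{proof}
Suppose first that $L/K$ has prime degree. By strong multiplicity one $\fg$ is
$\Gal(L/K)$-invariant, so it is the base change of a newform $\ff$ over $K$
\cite{Langlands}. The representations $\rho_{\ff,\ell}$ and $\rho_{E,\ell}$ have
the same irreducible restriction to $G_L$, so they differ by a character of
$\Gal(L/K)$. After twisting $\ff$ they are isomorphic. By induction such an
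$\ff$ exists for any abelian $L/K$. Comparing traces gives
$\rho_{\ff,\ell}\cong\rho_{E,\ell}$ for every $\ell$, and local--global
compatibility away from $\ell$ \cite{Carayol,Taylor} then identifies the level
and all the Euler factors.
\end{proof}

\section{The cyclic covers $C(n,R)$}\label{sec:covers}

From now on $K$ is totally real and $E$ is the elliptic curve $y^2=h(x)$, where
$h\in K[x]$ is a monic cubic. Write $O$ for its origin.

\subsection{The construction}
Let $n\ge3$ be odd and put $U_n=E\setminus E[2n]$. For a point $R$ of $U_n$
there is a unique function $f_{n,R}$ on $E$ with
\begin{equation}\label{eqn:div}
\divisor(f_{n,R})=(nR)-(-nR)-n\,(R)+n\,(-R),\qquad f_{n,R}(O)=1,
\end{equation}
because this divisor has degree $0$, sums to $O$, and does not involve $O$.
Comparing divisors and values at $O$ gives
\begin{equation}\label{eqn:sym}
f_{n,R}(-P)=f_{n,R}(P)^{-1}=f_{n,-R}(P).
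\end{equation}
Let $C(n,R)$ be the smooth projective curve given by
\[
C(n,R)\; :\; w^n=f_{n,R}(P),\qquad P\in E.
\]
Modulo $n$ the divisor \eqref{eqn:div} is $(nR)-(-nR)$, and $nR\ne -nR$. Hence
$C(n,R)\to E$ is a geometrically connected cover of degree $n$, totally ramified
over $\pm nR$ and unramified elsewhere. By Riemann--Hurwitz its genus is $n$. It
has automorphisms
\[
[\zeta]:(P,w)\mapsto(P,\zeta w)\quad(\zeta\in\mu_n),\qquad
\tau:(P,w)\mapsto(-P,w^{-1}),
\]
with $\tau^2=1$ and $\tau[\zeta]\tau=[\zeta]^{-1}$.

If $n=dm$ with $d,m\ge3$, the same comparison gives
$f_{n,R}=f_{d,mR}\cdot f_{m,R}^{\,d}$. Thus $w\mapsto w^m/f_{m,R}$ induces an
isomorphism
\begin{equation}\label{eqn:quot}
C(n,R)/\mu_m\cong C(d,mR),
\end{equation}
under which $[\zeta]$ becomes $[\zeta^m]$.

The curves $C(n,R)$ are the fibres of a smooth projective family over $U_n$,
defined over $K$. Indeed, by the seesaw principle \eqref{eqn:div} defines a
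function $f$ on $E\times U_n$, and we normalize this surface in the extension
$w^n=f$. Locally the result is obtained by taking an $n$-th root of a unit, or
of an equation for one of the two disjoint sections $\pm nR$. In both cases it
is smooth over $U_n$.

\subsection{The homology of $C(n,R)$}
Identify the Lie group $E(\C)$ with $(\R/\Z)^2$, with coordinates $(u,v)$. Let
$\alpha$ be the circle $v=1/2$ and $\beta$ the circle $u=1/2$.

\begin{lem}\label{lem:basis}
For $R\in U_n(\C)$ close to $O$, the preimage of $\alpha\cup\beta$ in $C(n,R)$
consists of $n$ disjoint copies
$\alpha_\zeta\cup\beta_\zeta=[\zeta](\alpha_1\cup\beta_1)$, $\zeta\in\mu_n$. The
loops $\alpha_\zeta$, $\beta_\zeta$ form a basis of $H_1(C(n,R),\Z)$.
Consequently $H_1(C(n,R),\Z)$ is free of rank $2$ over the group ring of $\mu_n$
for every $R\in U_n(\C)$.
\end{lem}
\begin{proof}
Uniformize $E$ by $z\in\C$, and let $r\in\C$ lift $R$. As both $n$ and the
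Weierstrass function $\sigma$ are odd,
\[
f_{n,R}(z)=\frac{\sigma(z-nr)}{\sigma(z+nr)}
\left(\frac{\sigma(z+r)}{\sigma(z-r)}\right)^{n}.
\]
This tends to $1$ uniformly on $\alpha\cup\beta$ as $r\to0$, so for small $r$ it
has a continuous $n$-th root there. That proves the first claim. The $2n$ loops
have unimodular intersection matrix and the genus is $n$, so they form a basis.
The last claim follows because $U_n(\C)$ is connected.
\end{proof}

For $R\in U_n(\Qbar)$ and a prime $\ell$, put
\[
V_\ell=T_\ell(\Jac C(n,R))\otimes_{\Z_\ell}\Qbar_\ell=H_1(C(n,R),\Qbar_\ell).
\]
For a character $\chi:\mu_n\to\Qbar^\times$, let $V_{\chi,\ell}$ be the subspace
on which each $[\zeta]$ acts as $\chi(\zeta)$. By Lemma~\ref{lem:basis} it is a
two-dimensional representation of $G_{K(\zeta_n,R)}$.

\section{An outline of the proof of Theorem~\ref{thm:main}}

Let $p\ge7$ be a prime and take $n=3p$. Fix characters $\eta$ and $\psi$ of
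$\mu_n$, of orders $3$ and $p$ respectively. Call $t\in\Z$ \textbf{admissible}
if $h(t)$ is totally negative and the point $R=(t,\sqrt{h(t)})$ lies in $U_n$.
Every sufficiently negative integer is admissible. For such $t$,
\[
M=K\bigl(\zeta_{15p},\sqrt{h(t)}\bigr)
\]
is a CM field, abelian over $K$. Let $L$ be its maximal totally real subfield.
We need two theorems about the spaces $V_{\chi,\ell}$ attached to $C(n,R)$.

\begin{thm}\label{thm:systems}
Let $t$ be admissible. The actions of $G_M$ on the spaces $V_{\chi,\ell}$ extend
to continuous representations $\rho_{\chi,\ell}$ of $G_L$ with the following
properties.
\begin{enumerate}
\item[(a)] $\rho_{\chi,\ell}$ has determinant $\epsilon_\ell$, is unramified
almost everywhere, and is de Rham above $\ell$ with Hodge--Tate weights
$\{0,1\}$ for every embedding.
\item[(b)] We have $\rho_{1,\ell}\cong\rho_{E,\ell}|_{G_L}$, and there is an
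elliptic curve $A/L$ with $\rho_{\eta,\ell}\cong\rho_{A,\ell}$ for all $\ell$.
\item[(c)] For almost all primes $\fq$ of $L$ there is an algebraic integer
$a_\fq(\chi)$ which equals $\tr\rho_{\chi,\ell}(\Frob_\fq)$ for every $\ell$
prime to $\fq$.
\item[(d)] If $\ell\in\{3,p\}$ and $\chi/\chi'$ has order $\ell$, then
$\rhobar_{\chi,\ell}\cong\rhobar_{\chi',\ell}$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:irred}
There is an admissible $t$ for which $\rhobar_{\eta,5}$, $\rhobar_{\eta,p}$ and
$\rhobar_{\psi,3}$ are irreducible on $G_M$.
\end{thm}

Granting these, we deduce Theorem~\ref{thm:main}. If $E$ has complex
multiplication, then $L(E,s)$ is the $L$-function of a Hecke character of a CM
quadratic extension of $K$, and $E$ is modular by automorphic induction
\cite[Section 12]{JL}. Otherwise, use Serre's theorem to choose $p\ge7$ with
$\rhobar_{E,p}(G_K)=\GL_2(\F_p)$, and then choose $t$ as in
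Theorem~\ref{thm:irred}. Since $M/K$ is abelian, $\rhobar_{E,p}(G_M)$ contains
$\SL_2(\F_p)$, so $\rhobar_{1,p}$ is also irreducible on $G_M$. Note that
$G_M\subseteq G_{L(\zeta_\ell)}$ for $\ell=3$, $5$, $p$.

Say that $\chi$ is \textbf{modular} if some newform over $L$ has Hecke
eigenvalue $a_\fq(\chi)$ at almost all $\fq$. As $\rhobar_{\eta,5}$ is
irreducible on $G_M$, Theorem~\ref{thm:5} applies to $A$, and so $\eta$ is
modular. Now consider the chain
\begin{equation}\label{eqn:chain}
\eta\;\xrightarrow{\ \ell=p\ }\;\eta\psi\;\xrightarrow{\ \ell=3\ }\;\psi
\;\xrightarrow{\ \ell=p\ }\;1 .
\end{equation}
For each arrow $\chi\to\chi'$, part (d) gives
$\rhobar_{\chi,\ell}\cong\rhobar_{\chi',\ell}$. These three residual
representations are $\rhobar_{\eta,p}$, $\rhobar_{\psi,3}$ and $\rhobar_{1,p}$,
all irreducible on $G_M$. If $\chi$ is modular, with newform $\ff$, then
$\rhobar_{\chi,\ell}\cong\rhobar_{\ff,\ell}$ by (c). In view of (a),
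Theorem~\ref{thm:lift} then applies to $\rho_{\chi',\ell}$, and $\chi'$ is
modular. The third application shows that
$\rho_{1,p}\cong\rho_{E,p}|_{G_L}$ comes from a newform over $L$. By
Lemma~\ref{lem:descent}, $E$ is modular.

It remains to establish Theorems~\ref{thm:systems} and~\ref{thm:irred}.

\section{Proof of Theorem~\ref{thm:systems}}

\subsection{A model over $L$}
Let $c$ be complex conjugation, the generator of $\Gal(M/L)$. It inverts $\mu_n$
and sends $R$ to $-R$. Let $c$ act on the function field $M(E)$ through the
constants. Then $c(f_{n,R})=f_{n,-R}=f_{n,R}^{-1}$ by \eqref{eqn:sym}, so $c$
extends to an involution of the function field $M(E)(w)$ of $C(n,R)$ by
\[
c(w)=w^{-1}.
\]
This involution commutes with $\tau$. It also commutes with every $[\zeta]$,
since $c(\zeta w)=(\zeta w)^{-1}$. Its fixed field therefore defines a model
$C/L$ of $C(n,R)$ for which the map $C\to E$, the involution $\tau$ and
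\emph{each} of the automorphisms $[\zeta]$ are defined over $L$. In particular
the action of $G_L$ on $V_\ell=T_\ell(\Jac C)\otimes\Qbar_\ell$ preserves
$V_{\chi,\ell}$. This defines $\rho_{\chi,\ell}$.

\subsection{Parts (a) and (b)}
The Weil pairing on $V_\ell$ is invariant under automorphisms of $C$. It
therefore pairs $V_{\chi,\ell}$ perfectly with
$V_{\chi^{-1},\ell}=\tau V_{\chi,\ell}$, and the form $\langle e,\tau e'\rangle$
on $V_{\chi,\ell}$ is non-degenerate. This form is alternating, because
\[
\langle e,\tau e'\rangle=\langle\tau e,e'\rangle=-\langle e',\tau e\rangle,
\]
and $G_L$ scales it by $\epsilon_\ell$. Hence
$\det\rho_{\chi,\ell}=\epsilon_\ell$. Being a summand of the Tate module of an
abelian variety, $\rho_{\chi,\ell}$ is unramified almost everywhere and de Rham,
with each Hodge--Tate weight equal to $0$ or $1$. By the determinant, the two
weights at any embedding add up to $1$. This proves (a).

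Since $C/\mu_n=E$, we have $\rho_{1,\ell}\cong\rho_{E,\ell}|_{G_L}$. Let $A$ be
the Jacobian of the quotient of $C$ by the group generated by $\mu_p$ and
$\tau$. Then $T_\ell(A)\otimes\Qbar_\ell$ is the space of $\tau$-invariants in
\[
V_\ell^{\mu_p}=V_{1,\ell}\oplus V_{\eta,\ell}\oplus V_{\eta^{-1},\ell}.
\]
Here $\tau$ acts as $-1$ on the first summand and exchanges the other two. The
invariants are thus isomorphic to $V_{\eta,\ell}$ as a $G_L$-module. In
particular $A$ has dimension $1$, and (b) follows.

\subsection{Parts (c) and (d)}
The branch locus $B=\{\pm nR\}$ is a closed point of $E/L$ with residue field
$M$. Discarding finitely many primes $\fq$, we may assume that $\fq\nmid n$,
that $\fq$ is unramified in $M$, and that $C\to E$ reduces to a cyclic cover of
smooth curves with the same group, totally ramified over the two distinct
reductions of $\pm nR$ and unramified elsewhere. We keep the same names for the
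reductions. Let $\F_q$ be the residue field of $\fq$, and $\Phi$ the $q$-power
Frobenius of $C$.

As $\Phi$ commutes with the deck transformations, it acts on the geometric fibre
over a point $P\in(E\setminus B)(\F_q)$ as $[\zeta_P]$ for a unique
$\zeta_P\in\mu_n$. Thus $[\zeta]^{-1}\Phi$ fixes $n$ points above each $P$ with
$\zeta_P=\zeta$, one point above each point of $B(\F_q)$, and nothing else. For
$\ell$ prime to $\fq$, the Lefschetz formula gives
\[
\tr\bigl([\zeta]^{-1}\Frob_\fq\mid V_\ell\bigr)
=b_\fq-n\cdot\#\{P:\zeta_P=\zeta\},
\qquad b_\fq=q+1-\#B(\F_q).
\]
The projector onto $V_{\chi,\ell}$ is
$\frac1n\sum_\zeta\chi(\zeta)[\zeta]^{-1}$. Therefore
\begin{equation}\label{eqn:trace}
\tr\rho_{\chi,\ell}(\Frob_\fq)
=-\sum_{P\in(E\setminus B)(\F_q)}\chi(\zeta_P)\;+\;
\begin{cases} b_\fq&\text{if }\chi=1,\\ 0&\text{if }\chi\ne1.\end{cases}
\end{equation}
The right-hand side is an algebraic integer that does not depend on $\ell$,
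which proves (c).

If $\fq$ splits in $M$, then $q\equiv1\pmod n$ and $\#B(\F_q)=2$. If $\fq$ is
inert, then its Frobenius in $\Gal(M/L)$ is $c$, so $q\equiv-1\pmod n$ and
$\#B(\F_q)=0$. In either case $n\mid b_\fq$. Now let $\ell$, $\chi$, $\chi'$ be
as in (d). Then $\ell\mid b_\fq$, and $\chi\equiv\chi'$ modulo the maximal ideal
of $\Zbar_\ell$. By \eqref{eqn:trace} and (a), the representations
$\rhobar_{\chi,\ell}$ and $\rhobar_{\chi',\ell}$ have the same trace and
determinant at almost all Frobenius elements. The theorems of Chebotarev and
Brauer--Nesbitt give (d). \qed

\section{The monodromy of the family $C(n,R)$}

In this section $n\ge3$ is again any odd integer. The group $\pi_1(U_n(\C),R)$
acts on the homology of $C(n,R)$, and this action commutes with $\mu_n$.

\begin{prop}\label{prop:monodromy}
Let $\ell\nmid2n$ be a prime and $\chi:\mu_n\to\Fbar_\ell^\times$ a non-trivial
character. Then the commutator subgroup of $\pi_1(U_n(\C),R)$ acts irreducibly
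on the $\chi$-eigenspace $H_\chi$ of $H_1(C(n,R),\Fbar_\ell)$.
\end{prop}
\begin{proof}
We may take as base point $R_0=(\delta,\delta)\in(\R/\Z)^2$, where
$0<\delta<1/(4n)$ is small enough for Lemma~\ref{lem:basis} to apply. Then
$H_\chi$ has the basis
\[
e_1=\sum_\zeta\chi(\zeta)^{-1}\alpha_\zeta,\qquad
e_2=\sum_\zeta\chi(\zeta)^{-1}\beta_\zeta .
\]
We compute the monodromy of the loop $R_s=(\delta+s,\delta)$, $0\le s\le1$,
which lies in $U_n(\C)$. Let $\theta:\R/\Z\to\R$ be the continuous function that
equals $n$ on $[\delta,\frac12-\delta]$, equals $-n$ on
$[\frac12+\delta,1-\delta]$, and is linear on the two remaining arcs. The shear
\[
\phi_s(u,v)=(u+s\,\theta(v),\,v)
\]
carries the branch points $\pm nR_0$ to the branch points
$\pm nR_s=\pm(n\delta+ns,\,n\delta)$. By homotopy lifting, the isotopy $\phi_s$
lifts to a continuous family of homeomorphisms $C(n,R_0)\to C(n,R_s)$ starting
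at the identity. So the monodromy is induced by some lift of $\phi_1$ to
$C(n,R_0)$. Any two lifts differ by a deck transformation, which is a scalar on
$H_\chi$. Up to a scalar we may therefore use whichever lift we like.

The map $\phi_1$ is the identity outside the two annuli
\[
S_0=\{|v|\le\delta\},\qquad S_1=\{|v-\tfrac12|\le\delta\},
\]
neither of which contains a branch point. On each of them it is the
$(\pm2n)$-th power of a Dehn twist. The core of $S_1$ is $\alpha$, so the
preimage of $S_1$ consists of $n$ annuli, with cores $\alpha_\zeta$. The cores
of $S_0$ and $S_1$ bound a cylinder containing exactly one branch point, where
the cover is totally ramified. So the preimage of $S_0$ is a single annulus, of
degree $n$ over $S_0$. Call its core $\gamma$. Writing $T$ for Dehn twists, we
see that one lift of $\phi_1$ is
\[
T_\gamma^{\mp2}\cdot\prod_\zeta T_{\alpha_\zeta}^{\pm2n},
\]
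with the same sign for all $\zeta$. The class of $\gamma$ is $\mu_n$-invariant
and $\chi\ne1$, so $\gamma$ has intersection number zero with every class in
$H_\chi$. Hence $T_\gamma$ acts trivially on $H_\chi$, and our lift acts by
$e_1\mapsto e_1$, $e_2\mapsto e_2\pm2n\,e_1$.

The same argument with $u$ and $v$ exchanged applies to the loop
$(\delta,\delta+s)$. Thus the monodromy group contains scalar multiples of
\[
\begin{pmatrix}1&\pm2n\\0&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&0\\\pm2n&1\end{pmatrix}.
\]
These two matrices generate $\SL_2(\F_\ell)$, as $\ell\nmid2n$. Scalars do not
affect commutators, so the commutator subgroup of the monodromy group contains
that of $\SL_2(\F_\ell)$. The latter is $\SL_2(\F_\ell)$ itself for $\ell\ge5$,
and the quaternion group of order $8$ for $\ell=3$. In both cases it acts
irreducibly on $\Fbar_\ell^{\,2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:irred}}

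We return to $n=3p$, and write $U$ for the curve $U_n$ over $K(\zeta_{15p})$.
Let $(\chi,\ell)$ be one of
\[
(\eta,5),\qquad(\eta,p),\qquad(\psi,3).
\]
Let $d$ be the order of $\chi$ and put $m=n/d$. In each case $\ell\nmid2d$. We
view $\chi$ as a character of $\mu_n/\mu_m\cong\mu_d$; its reduction modulo
$\ell$ is still non-trivial. The $\chi$-eigenspaces in
\[
\Jac C(d,mR)[\ell]\otimes\Fbar_\ell=H_1(C(d,mR),\Fbar_\ell)
\]
form an \'etale local system $\mathcal H_{\chi,\ell}$ on $U$ as $R$ varies. By
\eqref{eqn:quot}, $V_{\chi,\ell}$ is the $\chi$-eigenspace in
$H_1(C(d,mR),\Qbar_\ell)$, and the projector onto it is $\ell$-integral because
$\ell\nmid d$. So if $R$ comes from an admissible $t$, the stalk of
$\mathcal H_{\chi,\ell}$ at $R$ is the reduction of a $G_M$-stable lattice in
$V_{\chi,\ell}$. It is enough to make these three stalks irreducible.

Choose a connected finite \'etale Galois cover $W\to U$, with group $\Gamma$,
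which trivializes all three local systems. Multiplication by $m$ is an
unramified cover $U_n(\C)\to U_d(\C)$ with abelian deck group $E[m]$. The image
of $\pi_1(U_n(\C))$ therefore contains the commutator subgroup of
$\pi_1(U_d(\C))$. By Proposition~\ref{prop:monodromy}, with $d$ in place of $n$,
the group $\pi_1(U_n(\C))$ acts irreducibly on the stalks of each
$\mathcal H_{\chi,\ell}$. This action factors through $\Gamma$, so $\Gamma$ acts
irreducibly too.

The function field of $W$ is a finite extension of $\Q(x)$. By Hilbert's
irreducibility theorem \cite[Section 3.4]{SerreTopics}, for all integers $t$
outside a set of density zero, the fibre of $x:W\to\mathbb A^1_\Q$ over $t$ is
the spectrum of a field. Choose such a $t$ which is admissible. Then
$R=(t,\sqrt{h(t)})$ defines a closed point of $U$ with residue field $M$, and
the fibre of $W$ over this point is connected. Equivalently, the homomorphism
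$G_M\to\Gamma$ attached to $R$ is surjective. Hence $G_M$ acts irreducibly on
the three stalks at $R$. This proves Theorem~\ref{thm:irred}, and with it
Theorems~\ref{thm:main} and~\ref{thm:cubic}. \qed

\end{document}
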